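\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
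\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fl}{\operatorname{Fl}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem*{corom}{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

\title[Tautological Gromov--Witten cycles of K3 surfaces]{Double ramification cycles and tautological Gromov--Witten cycles of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
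The reduced Gromov--Witten theory of a family of K3 surfaces produces algebraic cycles on the fibre powers of the family. Pandharipande and Yin conjectured that these cycles are tautological modulo rational equivalence, and asked for the same statement with descendent insertions. We prove it, with descendents, over the moduli of polarized K3 surfaces, in every genus and for curve classes of any divisibility. In particular, all descendent cycles of any projective K3 surface lie in the Beauville--Voisin ring. The main step is a formula for the double ramification cycle on the space of stable maps in terms of moduli spaces of one-dimensional sheaves. We obtain it by deforming the neighbourhood of a curve and splitting the double ramification locus according to torsion data.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Curves in a toric surface are governed by the double double ramification cycle, which is known modulo rational equivalence. Building on this, Blomme, Carocci and Urundolil Kumaran \cite{BCU} split that cycle according to a Weil pairing. They show that the pieces are tautological and obey a multiple cover formula, both in the Chow ring. One of their stated aims is to reach K3 surfaces.

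\medskip

For K3 surfaces the available theory is cohomological. Invariants in primitive classes are computed in \cite{MPT} by moving the surface in its moduli space, which loses track of rational equivalence. Imprimitive classes are the subject of the multiple cover conjecture of \cite{OP16}. Oberdieck and Pandharipande \cite{OP26} deduce it from a conjectural GW/PT correspondence for families of relative threefolds.

\medskip

In this paper we prove that the Gromov--Witten cycles of K3 surfaces are tautological in the Chow ring, in all curve classes. No GW/PT correspondence is assumed.

\subsection{Gromov--Witten cycles of K3 surfaces}

Let $\Lambda$ be a primitive hyperbolic sublattice of the K3 lattice and let $H\in\Lambda$ have positive square. We denote by $Y=Y_{\Lambda,H}$ the moduli stack of K3 surfaces $S$ with a primitive embedding $\Lambda\subset\Pic(S)$ for which $H$ is ample. Let $\pi\colon\X\to Y$ be the universal surface and $\X^n$ its fibre powers. For $\beta\in\Lambda$ with $H\cdot\beta>0$, the space of stable maps to the fibres of $\pi$ carries a reduced virtual class and has morphisms
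\[\Mb_{g,n}\xleftarrow{\ \st\ }\Mb_{g,n}(\pi,\beta)\xrightarrow{\ \ev\ }\X^n .\]

Pandharipande and Yin \cite{PY} define a tautological ring $\sR^*(\X^n)\subset\CH^*(\X^n)$, built from diagonals, divisors, Chern classes and Noether--Lefschetz loci. They prove that $\sR^*(Y)$ is generated by the Noether--Lefschetz loci alone. On a single surface $S$, their ring restricts into the \emph{Beauville--Voisin ring} of $S^n$, generated by the diagonals and by $\Pic(S)$.

They conjecture that $\ev_*[\Mb_{g,n}(\pi,\beta)]^\red$ is tautological, both in families and for a fixed surface \cite[Conjectures 1 and 2]{PY}. They also point out that a version with descendents would allow every tautological relation on $\Mb_{g,n}$ to be exported to $\X^n$. The cases needed to export the WDVV and Getzler relations are treated by hand in \cite{PY}. For a fixed surface and a primitive class, B\"ulles \cite{Bue} proved the statement with descendents in cohomology.

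\begin{theom}[\textbf{\ref{theo:tautological}}]
For all $g,n,\beta$, all $k_i\geqslant0$ and every tautological class $\alpha$ on $\Mb_{g,n}$,
\[\ev_*\Big(\psi_1^{k_1}\cdots\psi_n^{k_n}\cdot\st^*\alpha\cap[\Mb_{g,n}(\pi,\beta)]^\red\Big)\in\sR^*(\X^n).\]
In particular, for every projective K3 surface $S$ and every nonzero effective class $\beta$, the corresponding cycle on $S^n$ lies in the Beauville--Voisin ring.
\end{theom}

Integrating over the fibres, all descendent invariants of the universal family are Noether--Lefschetz classes in $\CH^*(Y)$.

\begin{rem}
The theorem proves Conjecture 2 of \cite{PY} in full, with descendents. It proves Conjecture 1, with descendents, on the locus where $H$ is ample. The moduli spaces of \cite{PY} also contain surfaces on which $H$ is only nef. These form Noether--Lefschetz divisors, and we do not extend the family statement across them.

For a fixed surface the difficulty lies entirely in the descendents. Without them, the cycle can be read off from the universal divisor over the projective space $|\beta|$.
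\end{rem}

\subsection{A sheaf formula for the double ramification cycle}

\subsubsection{Sheaf cycles}
Let $M_\beta\to Y$ be the moduli space of stable one-dimensional sheaves with $c_1=\beta$ and $\chi=1$, and let $\FF$ be a universal sheaf. For $a\in\ZZ$ there is a derived power $\FF^{(a)}$, see Section~\ref{sec:sheafcycles}. On a smooth curve it is essentially the $a$-th power of the line bundle $\FF$. For $\bfa\in\ZZ^n$ with $\sum a_i=0$, we set
\[\sF_\beta(\bfa)=\ch_n\,Rp_*\big(\FF_1^{(a_1)}\otimes\cdots\otimes\FF_n^{(a_n)}\big)\in\CH^n(\X^n),\]
where $p\colon M_\beta\times_Y\X^n\to\X^n$ is the projection.

For $\bfb\in\ZZ_{>0}^s$, take the class $\sF_\beta(\bfa,b_1,-b_1,\dots,b_s,-b_s)$, restrict each of the last $s$ pairs of factors to the diagonal, and push forward to $\X^n$. We denote this \emph{trace} by $\sF_\beta(\bfa;\bfb)$.

\begin{expl}
Let $f$ be the fibre class of a general elliptic K3 surface $S$ with a section. Then $M_f\cong S$ and $\sF_f(1,-1)$ is minus the diagonal. Its trace is $-24$, which up to sign counts the nodal fibres. In general, traces detect the nodes of the curves.
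\end{expl}

\subsubsection{Results}

\begin{theom}[\textbf{\ref{theo:formula}}]
Let $\beta$ have divisibility $m$. There are rational numbers $c(k,\bfa',\bfb)$, almost all zero and depending only on $(g,\bfa,\beta^2,m)$, such that in $\CH^n(\X^n)$
\[\ev_*\big(\st^*\DR_g(\bfa)\cap[\Mb_{g,n}(\pi,\beta)]^\red\big)=\sum_{k|m}\ \sum_{\bfa',\bfb}c(k,\bfa',\bfb)\,\sF_{\beta/k}(\bfa';\bfb).\]
\end{theom}

The terms with $k>1$ are supported on multiple curves. The constants are determined by local multiplicities, which we do not compute.

\subsection{The multiple cover formula in the Chow ring}

As a consequence, the K3 analogue of the Chow-valued formula of \cite{BCU} can be formulated, and in a large range it is no stronger than the numerical one. Below, $o$ is the Beauville--Voisin class \cite{BV} and $\Delta$ stands for the diagonals.

\begin{corom}[\textbf{\ref{coro:MCF}}]
Let $\beta$ be an ample class of divisibility $m$ on a K3 surface $S$, and let $\alpha$ be a homogeneous tautological class on $\Mb_{g,n}$. The cycle $\ev_*(\st^*\alpha\cap[\Mb_{g,n}(S,\beta)]^\red)$ equals $P_{\alpha,\beta^2,m}(\Delta,\beta,o)$, for a polynomial that does not depend on $S$. If $n\leqslant43$, or if $S$ has finite-dimensional motive, the identity
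\begin{equation}\label{eq:MCF}
P_{\alpha,\beta^2,m}(\Delta,\beta,o)=\sum_{k|m}k^{3g-3+n-\deg\alpha}\,P_{\alpha,\beta^2/k^2,1}(\Delta,\beta/k,o)
\end{equation}
holds in $\CH^*(S^n)$ if and only if it holds in cohomology.
\end{corom}

In cohomology, \eqref{eq:MCF} is the multiple cover conjecture of \cite{OP16}. We do not prove that conjecture here.

\subsection{Ideas of proof}

We twist the double ramification condition by a varying line bundle $\L$ of degree zero on the image curve. After this twist, both sides of the sheaf formula are supported in their expected dimension. For sheaves this follows from a translation argument due to Mumford and Arinkin \cite{Ari}. Both sides are thus honest cycles, and to compare them we only need to compare multiplicities.

\medskip

Multiplicities are local, so we may deform a neighbourhood of the curve and forget the rest of the surface. This idea is taken from the work of Pardon \cite{Par} on threefolds, which in turn follows Ionel and Parker \cite{IP}. In a versal deformation, a general point of each component is a multiple of an irreducible nodal curve. Much as in \cite{BCU}, the components are then sorted by the order of a torsion line bundle. We show that the multiplicity of a component depends only on this discrete data, and that the sheaf cycles form a triangular system. This gives the formula.

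\medskip

The sheaf cycles are tautological by wall-crossing to Hilbert schemes of points, using the master spaces of Mochizuki \cite{Moc}. Tautological classes on moduli of sheaves are studied from another angle in \cite{BFMS}. Finally, Pixton's formula recovers all descendents from the double ramification cycles, by a manipulation close to that of \cite{CJWZ}. A cohomological reduction of descendents to the relative geometry of $S\times\PP^1$ appears in \cite{OP26}.

\subsection{Future directions}

The sheaf formula makes no essential use of the polarization, which is needed for the wall-crossing. A wall-crossing argument for a nef class would extend the main theorem to quasi-polarized surfaces. It would also be useful to compute the multiplicities of Proposition~\ref{prop:universal}. They would make the formula explicit, and could give \eqref{eq:MCF} for all $n$.

\subsection{Plan of the paper}

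Section~\ref{sec:background} collects background. In Section~\ref{sec:local} we define the two kinds of cycles near a curve and bound their supports. Section~\ref{sec:types} splits the supports into types and studies multiplicities. The sheaf formula is proved in Section~\ref{sec:formula}, and the main theorem in Section~\ref{sec:tautological}.

\section{Background}\label{sec:background}

We work over $\CC$ with rational coefficients. We add level structure whenever we need $Y$ to be a scheme, and we replace $H$ by a multiple that is represented by a line bundle on $\X$.

\subsection{Tautological classes}

For $\beta\in\Lambda$, let $\bar\beta\in\CH^1(\X)$ be the class that restricts to $\beta$ on the fibres and satisfies $\pi_*(\bar\beta\,c_2(T_\pi))=0$. Let $\lambda$ be the Hodge class. A primitive extension $\Lambda\subset\Lambda'$ gives a finite map $Y_{\Lambda',H}\to Y$, called a Noether--Lefschetz locus.

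The rings $\sR^*(\X^n)$, for all $\Lambda$ and all $n\geqslant0$, form the smallest system of subrings with two properties. It contains the diagonals and the classes $\bar\beta$, $c_2(T_\pi)$, $\lambda$. It is stable under pull-back and push-forward along projections, and under push-forward from Noether--Lefschetz loci. This is the restriction to $Y$ of the ring of \cite{PY}. Indeed, the divisor classes used there differ from the $\bar\beta$ by $\kappa$ classes, and $\lambda$ is a combination of Noether--Lefschetz divisors.

\subsection{Reduced classes}\label{sec:reduced}

The obstruction theories of stable maps, sheaves and pairs on a K3 surface surject onto $H^2(\O)$. The reduced theory removes this quotient \cite{MP,KT,STV}. Equivalently, enlarge $Y$ locally to $Y\times\mathbb D$, where $\mathbb D$ is a disc along which $\beta$ is obstructed to first order. This does not change the moduli spaces, and the ordinary virtual class over $Y\times\mathbb D$ is the reduced class.

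A virtual class depends only on the moduli space and on the K-class of its obstruction theory \cite{Sie}. We use this to identify virtual classes, in particular in the following \emph{splitting rule}; compare \cite{PY}.

Suppose that $\beta=\beta_1+\beta_2$ with both classes nonzero and effective on some fibre. The decomposition persists over a locus $Y'\to Y$ which is either a Noether--Lefschetz divisor or $Y$ itself, and only finitely many such loci occur. Consider a moduli space $Z_1\times_{Y'}Z_2$ of split objects, with the obstruction theory reduced for $\beta$. One of its two copies of $H^2(\O)$ remains, as the normal bundle of $Y'$ or as an excess bundle. So its virtual class is the product over $Y'$ of the reduced classes of $Z_1$ and $Z_2$, multiplied by $-\lambda$ when $Y'=Y$.

\subsection{The universal double ramification cycle}\label{sec:DR}

In the smooth Picard stack of degree $0$ line bundles on prestable curves of genus $g$, let $E$ be the closure of the locus of trivial bundles on smooth curves. Its class is the universal double ramification cycle $\DR$ of \cite{BHPSS}. We regard it as a class with supports in $E$.

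If $(\Gamma,\N)\in E$, there are integers $s_h$ on the half-edges of the dual graph, opposite on each edge, such that $\N(\sum s_hq_h)$ is trivial on the normalization of $\Gamma$. Here $q_h$ is the corresponding preimage of a node. By the invariance properties of \cite{BHPSS}, the pull-back of $\DR$ by $\O(\sum a_ip_i)$ on a family of prestable marked curves is $\st^*\DR_g(\bfa)$.

\section{Cycles in the neighbourhood of a curve}\label{sec:local}

\subsection{Local families}

\begin{defi}
A \emph{local family} is a holomorphic submersion $\U\to T$ of relative dimension two onto a manifold, with a line bundle $\L$ on $\U$ and a compact effective divisor $D$ in a fibre $U$. We require $\L$ and $K_{\U/T}$ to have degree zero on all compact curves in the fibres. Everything is considered as a germ along $D$.
\end{defi}

Let $B$ be the germ at $D$ of the relative Douady space of divisors, and let $\D\to B$ be the universal curve. It is projective, since small discs transverse to the components of $D$ define a relatively ample divisor. All our cycles live on the fibre power $\D^n\subset B\times_T\U^n$ and have dimension
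\[N=\dim T+n-1 .\]

For a point of $B$ we write $D=\sum m_iC_i$ and let $\nu\colon\bigsqcup\tC_i\to D$ be the normalization of the reduced curve. The genus of $\tC_i$ is denoted by $h_i$.

\begin{defi}
The \emph{torsion locus} $\Sigma\subset\D^n$ is the set of $(D,x_1,\dots,x_n)$ with the following property. There are an integer $r\geqslant1$ and a divisor $\Xi$ on $\bigsqcup\tC_i$, with $\nu_*\Xi$ supported on the $x_j$, such that
\begin{equation}\label{eq:torsion}
\L^{rm_i}(\Xi)|_{\tC_i}\cong\O\quad\text{for all }i.
\end{equation}
\end{defi}

Such a divisor $\Xi$ lies over the $x_j$ and the singular points of $\bigcup C_i$. So for fixed $(D,x)$, the condition confines $\nu^*\L$ to a countable subset of $\prod\Pic^0(\tC_i)$. We write $\dim\Sigma\leqslant N$ if every analytic subset contained in $\Sigma$ has dimension at most $N$.

\subsection{The stable map cycle}

Let $\Mb_{g,n}(\U/T)$ be the analytic stack of stable maps $f\colon\Gamma\to U_t$ whose image cycle lies in $B$. It is proper over $B$, because its points are stable maps to the fibres of $\D\to B$.

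As in \cite{Par}, we use its virtual class in Borel--Moore homology. The construction of \cite{BF} applies unchanged. The obstruction property of $R\Gamma(f^*T_{\U/T})$ is checked over Artinian bases, where the data are algebraic. A relatively ample bundle gives a global two-term resolution, and the class is obtained by intersecting the resulting cone with the zero section. It has dimension $\dim T+g-1+n$ and commutes with Gysin restriction to submanifolds of $T$.

Given $\bfa\in\ZZ^n$ with $\sum a_j=0$, we cap this class with the pull-back of $\DR$ by $f^*\L(\sum a_jp_j)$, keeping the supports, and push forward to $\D^n$. The result $\sG_{g,\bfa}$ is a homology class of complex dimension $N$ on an analytic subset of $\D^n$.

\subsection{The sheaf cycles}\label{sec:sheafcycles}

A one-dimensional sheaf with $\chi=1$ is stable if and only if all its proper subsheaves have $\chi\leqslant0$. Let $M\to B$ be the moduli space of such sheaves on the fibres of $\U$, mapping to $B$ by the Fitting support. It is closed in Simpson's moduli space for $\D/B$, hence projective over $B$. It has a universal sheaf $\FF$ and expected dimension $\dim T+D^2+1$.

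Choose a locally free resolution $E_1\to E_0$ of $\FF$ on $M\times_T\U$ and set
\[\FF^{(a)}=\Sym^a[E_1\to E_0]\ \ (a>0),\qquad\FF^{(0)}=\O_\D,\qquad\FF^{(a)}=\Sym^{-a}[E_0^\vee\to E_1^\vee]\ \ (a<0).\]
These are perfect complexes supported on $\D$, independent of the resolution. Near a smooth point of a curve, $\FF$ is a line bundle on $\D$. There $\FF^{(a)}$ is its $a$-th power, twisted by a power of $\O(\D)$ if $a<0$.

Let $\P=\det R\Gamma(\FF\otimes\L)\otimes\det R\Gamma(\FF)^{-1}$, a line bundle on $M$, and let
\[\K_\bfa=R\rho_*\big(\P\otimes\FF^{(a_1)}_1\otimes\cdots\otimes\FF^{(a_n)}_n\big),\qquad\rho\colon M\times_T\U^n\to B\times_T\U^n.\]
Since $\sum a_j=0$, this does not depend on the choice of $\FF$.

\subsection{Supports}

\begin{prop}\label{prop:support}
At every point $(D,x)$ of the support of $\sG_{g,\bfa}$ or of $\K_\bfa$, condition \eqref{eq:torsion} holds for some $r$ and $\Xi$ with $\nu_*\Xi=r\sum a_jx_j$.
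\end{prop}

\begin{proof}
\textbf{Stable maps.} By Section~\ref{sec:DR}, $f^*\L(\sum a_jp_j+\sum s_hq_h)$ is trivial on each normalized component of $\Gamma$. Take norms to $\tC_i$ and multiply over the components that dominate $C_i$. This gives \eqref{eq:torsion} with $r=1$. In $\nu_*\Xi$ the two branches of each node cancel, and each contracted component carries a divisor of degree zero. Hence $\nu_*\Xi=\sum a_jx_j$.

\medskip
\textbf{Sheaves.} Let $G$ be the Picard stack of line bundles on $D$ of degree zero on every component, with universal bundle $\N$. It is connected, and it acts by tensor product on the projective scheme $M_D$. Write $\sigma$ for the action. For $\N'\in\Pic(G)$, call a coherent sheaf $\H$ \emph{$\N'$-invariant} if $\sigma^*\H\cong\N'\boxtimes\H$.

If such a sheaf has a nonzero cohomology group $V$, then $\N'\otimes V\cong\O_G\otimes V$. Taking determinants, $\N'$ is torsion. We now reduce to this observation.

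Let $\mathfrak m$ be the maximal ideal of $(D,x)$, and suppose that $\K_\bfa$ is nonzero at this point. By the theorem on formal functions, some graded piece $\J$ of the $\mathfrak m$-adic filtration of $\O_{M\times_T\U^n}$ satisfies
\[R\Gamma\Big(M_D,\ \P\otimes\J\otimes^L\bigotimes\nolimits_j\FF^{(a_j)}|_{x_j}\Big)\neq0 .\]
The relative Picard stack is smooth over $B$ and acts on $M$, so $\J$ is $\O$-invariant. Near $x_j$, a trivialization of $\N$ identifies $\FF\otimes\N$ with $\FF$. Changing it by a unit $u$ acts on $\FF^{(a_j)}|_{x_j}$ by $u(x_j)^{a_j}$, up to homotopy. Therefore the cohomology sheaves of $\J\otimes^L\bigotimes\FF^{(a_j)}|_{x_j}$ are $\N_1$-invariant, where $\N_1=\bigotimes\N_{x_j}^{a_j}$.

Invariance is preserved when we filter by powers of an invariant ideal. It is also preserved when we take the kernel or cokernel of the map from a sheaf to its pull-back to the normalization of its support. By induction on the support, we find the normalization $X$ of an invariant subvariety, and an $\N_1$-invariant sheaf $\H$ on $X$, with $H^*(X,\P\otimes\H)\neq0$.

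The bundle $\P|_X$ is algebraically trivial, since $\L|_D$ lies in the connected stack $G$. So it comes from the Albanese variety of $X$, on which $G$ acts by translations. Hence it is $\N_2$-invariant, where $\N_2$ is its pull-back along an orbit $\N\mapsto F\otimes\N$. In the Grothendieck group of $D$, the sheaf $F$ equals $\sum m_i[\nu_*\O_{\tC_i}]$ plus classes of points. It follows that $\N_2=\bigotimes_i\langle\L^{m_i},\N\rangle_{\tC_i}$ in terms of Deligne pairings. By the observation above, $\N_1\otimes\N_2$ is torsion.

The curve $D$ supports a stable sheaf, so it is connected. We can thus choose $\Xi_0$ of degree zero on each $\tC_i$ with $\nu_*\Xi_0=\sum a_jx_j$. Then $\N_1\otimes\N_2$ is pulled back from the self-dual abelian variety $A=\prod\Pic^0(\tC_i)$, where it corresponds to the point $(\L^{m_i}(\Xi_0)|_{\tC_i})_i$. The kernel of $\Pic^0(A)\to\Pic(G)$ is the image of the character group of the affine part of $\Pic^0(D)$. It consists of classes of divisors $\Xi_1$ with $\nu_*\Xi_1=0$. This proves the claim.
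\end{proof}

\begin{defi}
A local family is \emph{regular} if $\dim\Sigma\leqslant N$ for every $n$, and if $M$ is smooth of the expected dimension over each integral divisor $D/k$, $k\geqslant1$.
\end{defi}

In a regular family, $\sG_{g,\bfa}$ is an $N$-dimensional cycle by Proposition~\ref{prop:support}. We define further cycles as follows.
\begin{itemize}
\item $\sK_\bfa$ is the alternating sum of the $N$-dimensional cycles of the cohomology sheaves of $\K_\bfa$.
\item For $\bfb\in\ZZ^s_{>0}$, denote the last $2s$ points of $\D^{n+2s}$ by $y_1,z_1,\dots,y_s,z_s$. Apply to $\sK_{(\bfa,b_1,-b_1,\dots,b_s,-b_s)}$ the Gysin map for the $s$ diagonals $y_j=z_j$ in $\U\times_T\U$, and push forward to $\D^n$. This gives $\sK_{\bfa,\bfb}$. The weights of $y_j$ and $z_j$ cancel in Proposition~\ref{prop:support}, so this class is supported in $\Sigma$ and is again a cycle.
\item $\sK^{k,r}_{\bfa,\bfb}$ is the cycle $\sK_{\bfa,\bfb}$ formed near $D/k$ with the line bundle $\L^r$, pushed forward by multiplication of divisors by $k$. It is zero if $D/k$ is not integral.
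\end{itemize}
Here and above, a divisor is called integral if its coefficients are integers.

\begin{lem}\label{lem:restriction}
Let $T_1\subset T$ be a submanifold such that both families are regular. Then the cycles $\sG_{g,\bfa}$ and $\sK^{k,r}_{\bfa,\bfb}$ over $T_1$ are the Gysin restrictions of those over $T$.
\end{lem}

\begin{proof}
For $\sG_{g,\bfa}$ this is a property of the virtual class. The space $M$ meets $T_1$ transversally, so $\K_\bfa$ restricts to the corresponding complex in the derived sense. Its support meets $T_1$ properly, and Serre's intersection formula gives the claim for $\sK_\bfa$. The remaining operations commute with Gysin maps.
\end{proof}

\section{Splitting according to type}\label{sec:types}

\subsection{Versal families}

Let $\mathfrak a$ be the Atiyah algebra of $\L|_U$, an extension of $T_U$ by $\O_U$. We call a local family \emph{versal} if its Kodaira--Spencer map to $H^1(D,\mathfrak a|_D)$ is surjective. The property passes to nearby points of $B$ and to subdivisors of $D$.

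The group $H^1(D,\mathfrak a|_D)$ contains the obstruction to embedding a given deformation of $(D,\L|_D)$ into the family. So in a versal family, \emph{$B$ is smooth over the stack $\mathfrak P$ of abstract projective curves with a line bundle}.

\begin{lem}\label{lem:enlarge}
Finitely many local families with the same central germ $(U,\L,D)$ embed in a common versal family.
\end{lem}

\begin{proof}
Let $U_1$ be a union of small bidiscs, one centred at a general point of each component of $D$. Let $U_0$ be a Stein neighbourhood of the complement in $D$ of smaller discs. After shrinking, each family is trivial over $U_0$ and over $U_1$, so it is given by a gluing automorphism of $\L$ on $U_0\cap U_1$. Compose these automorphisms, using independent parameters. Then compose with the flows of finitely many sections of $\mathfrak a$ on $U_0\cap U_1$ whose \v Cech classes span $H^1(D,\mathfrak a|_D)$.
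\end{proof}

A stable sheaf $F$ with support $D$ is an $\O_D$-module. Its obstruction map therefore factors through a map $H^1(D,T_U|_D)\to\Ext^2(F,F)$. We call the germ \emph{unobstructed} if this map is surjective for all such $F$, and likewise for each integral $D/k$. In a versal family this says that $M$ is smooth of the expected dimension. As $M\to B$ is proper, the obstructed points form a closed analytic subset of $B$.

A germ with a symplectic form $\varpi$ is unobstructed. Indeed, $\Ext^2(F,F)=\CC$ in this case. If $F$ deforms in a direction $\xi$, then so does its support, which forces $\int_D\xi\lrcorner\varpi=0$. This linear form on $H^1(D,T_U|_D)$ is nonzero.

\subsection{Types}

Let $C$ be an irreducible curve with $\delta$ nodes and no other singularities. Let $\tC$ be its normalization, of genus $h$, and let $q'_l,q''_l$ be the preimages of the nodes. Take distinct smooth points $x_1,\dots,x_n$. For $r\geqslant1$, $\bfw\in\ZZ^\delta$ and $\bfa\in\ZZ^n$ with $\sum a_j=0$, consider the relation
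\begin{equation}\label{eq:relation}
\L^r\Big(\sum a_jx_j+\sum w_l(q'_l-q''_l)\Big)\Big|_{\tC}\cong\O .
\end{equation}

\begin{defi}
The point $(kC,x)$ has \emph{type} $\omega=(k,h,\delta,r,\bfa,\bfw)$ if \eqref{eq:relation} holds, and fails for $(r,\bfa,\bfw)/e$ whenever $e>1$ divides all entries. The vector $\bfw$ is taken up to signs and permutations. For $h=0$ the relation is automatic, and we only allow $(r,\bfa,\bfw)=(1,0,0)$.
\end{defi}

In a versal family, the nearby points of the same form that satisfy the same relation make up a smooth germ of dimension $N$. We call it a \emph{branch of type $\omega$}. A very general point of a branch has only one type, because the marked points of a very general curve of positive genus satisfy no linear equivalence.

\begin{prop}\label{prop:structure}
In a versal family $\dim\Sigma\leqslant N$. Every irreducible analytic subset of $\Sigma$ of dimension $N$ is a branch near a general point. In particular, a versal family with unobstructed central germ is regular.
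\end{prop}

\begin{proof}
Let $W\subset\Sigma$ be irreducible. On an open part of $W$ the $m_i$ and $h_i$ are constant and the $C_i$ vary holomorphically. This part maps injectively to the space of $n$-pointed deformations in $\U$ of the reduced curve $C=\sum C_i$.

By versality, the Douady space at $C$ is smooth over $\mathfrak P$. Its dimension is $\dim T+p_a(C)-1$, since $K_U\cdot C=0$. Preserving the total $\delta$-invariant is a condition of codimension $\delta(C)$, and a general curve satisfying it is nodal \cite{DH}. Condition \eqref{eq:torsion} has further codimension $\sum h_i$. As $p_a(C)-1-\delta(C)=\sum(h_i-1)$, we obtain
\[\dim W\leqslant\dim T+n-\#\{\text{components of }C\}\leqslant N.\]
If equality holds, then $C$ is irreducible and $(C,x)$ is general among pointed equigeneric deformations. So $C$ is nodal and the $x_j$ are distinct smooth points. By Baire's theorem, a single relation \eqref{eq:relation} holds on an open part of $W$.
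\end{proof}

\begin{lem}\label{lem:connected}
The moduli space of triples $(C,x,\L|_C)$ of a given type is connected.
\end{lem}

\begin{proof}
It is a $(\CC^*)^\delta$-bundle over the space of pointed curves $\tC$ with a line bundle satisfying \eqref{eq:relation}. The case $h=0$ is clear, so let $h\geqslant1$.

On a fixed pointed curve, the solutions of \eqref{eq:relation} form a torsor under $H_1(\tC,\ZZ/r)$. Moving $x_j$ or $q'_l$ around a loop translates a solution by $\pm a_j$ or $\pm w_l$ times the class of the loop. Let $e=\gcd(r,\bfa,\bfw)$. The orbits of these translations are the fibres of the map sending $\L$ to the $e$-torsion bundle obtained by dividing all coefficients in \eqref{eq:relation} by $e$. By definition of the type, this bundle has order exactly $e$. The mapping class group acts transitively on such bundles.
\end{proof}

\subsection{Multiplicities}

\begin{prop}\label{prop:universal}
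Let $Z$ be one of the cycles $\sG_{g,\bfa}$ or $\sK^{k,r}_{\bfa,\bfb}$. In a versal unobstructed family, the coefficient in $Z$ of a branch depends only on the type of the branch. Among the types with given first three entries, only finitely many have nonzero coefficient.
\end{prop}

\begin{proof}
Fix a point $(kC,x)$ of type $\omega$ in an unobstructed germ $U$.

\medskip
\textbf{Step 1: Independence of the family.} By Lemma~\ref{lem:enlarge} it suffices to compare two versal families $T_1\subset T$. Both $B_1$ and $B$ are smooth over $\mathfrak P$. So $B\cong B_1\times\mathbb B$ over $\mathfrak P$, where the coordinates of the ball $\mathbb B$ are the equations of $T_1$. Branches of all types are defined in terms of the abstract curve, its marked points and its line bundle. By Proposition~\ref{prop:structure}, every component of $Z$ is therefore a product with $\mathbb B$. Restriction to $T_1$ preserves the coefficients of such a cycle, and Lemma~\ref{lem:restriction} concludes.

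The coefficient is thus an invariant of the unobstructed germ. It is locally constant when the germ and the point $(kC,x)$ vary holomorphically, keeping the relation \eqref{eq:relation}. Indeed, in a versal enlargement these points stay on one branch.

\medskip
\textbf{Step 2: Independence of the germ.} Let $U$ and $U'$ be unobstructed germs along the same curve $C$, with the same $\L|_C$. Cover both by bidiscs at the nodes and at one smooth point, with coordinates that agree on $C$, and by a tubular neighbourhood $C^\circ\times\{|y|<\epsilon\}$ of the remaining open curve $C^\circ$. Along each annulus, the gluing has the form
\[(z,y)\longmapsto\big(z+y\,\varphi(z,y),\ y\,\gamma(z,y)\big),\]
with $\gamma$ a unit, and $\L$ has a transition function $\theta$. We can arrange that $\theta=\theta'$ on $C$.

The two normal bundles of $C$ have the same degree, so the winding numbers of $\gamma'/\gamma$ on the annuli add up to zero. After multiplying $y$ by a unit on $C^\circ$, we may assume that they all vanish. We can then interpolate $\varphi$, $\log\gamma$ and $\theta$ linearly. This gives a family of germs along $C$ over a connected neighbourhood of $[0,1]$ in $\CC$. The obstructed members form a proper analytic subset, which is discrete. By Step 1, $U$ and $U'$ give the same coefficient.

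\medskip
\textbf{Step 3: Conclusion.} Every triple $(C,x,\L|_C)$ is realized by an unobstructed germ. To see this, take a neighbourhood of the zero section in $T^*\tC$, and glue it to itself at each pair $q'_l,q''_l$ by $(u,v)\mapsto(v,-u)$ in Darboux coordinates. The result is symplectic, and $\L$ extends to it by extending a divisor. A versal family through this germ realizes all nearby triples. So the coefficient is a locally constant function of the triple, and it is constant by Lemma~\ref{lem:connected}.

For finiteness, fix $k$ and $(C,x)$. The maximal compact subgroup of $\Pic^0(C)$ surjects onto $\Pic^0(\tC)$, so it contains a bundle of each type. Finitely many versal families cover this subgroup, and in each of them $Z$ has finitely many components near the central point.
\end{proof}

\subsection{Triangularity}

\begin{prop}\label{prop:triangular}
Let $\bfb\in\ZZ^s_{>0}$ and consider a branch $W$ with $k=1$ and $\delta$ nodes.
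\begin{enumerate}
\item If $\delta>s$, the coefficient of $W$ in $\sK^{1,r}_{\bfa,\bfb}$ is zero.
\item If $\delta=s$, it is nonzero if and only if \eqref{eq:relation} holds along $W$ for some $\bfw$ with $|w_l|<b_l$, for some numbering of the nodes.
\end{enumerate}
\end{prop}

\begin{proof}
Near $W$ the curves are irreducible and nodal, of arithmetic genus $p=h+\delta$, and $M$ is their compactified Jacobian. When the $x_j$ are smooth points, $\P\otimes\bigotimes\FF^{(a_j)}|_{x_j}$ is fibrewise the Poincar\'e bundle attached to $\L(\sum a_jx_j)$. Its cohomology vanishes unless $\L(\sum a_jx_j)$ is trivial on the curve \cite{Ari}. For smooth curves, its direct image is a line bundle on the trivial locus placed in degree $p$, by Mumford's computation.

By versality, the trivial locus is smooth and transverse to the locus of singular curves. By Proposition~\ref{prop:structure}, every component of $\sK_\bfa$ meets the locus where the $x_j$ are smooth points. So, applying this with $n+2s$ points and with $\L^r$, the cycle whose trace we take is $(-1)^p[Z]$. Here $Z$ is the closure of the locus of smooth curves on which
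\[\L^r\Big(\sum a_jx_j+\sum b_j(y_j-z_j)\Big)\cong\O.\]
We determine where $Z$ meets the diagonals $y_j=z_j$ over a very general point of $W$.

Let $u_lv_l=\varepsilon_l$ be the local equation of the $l$-th node. Choose a basis of differentials normalized on $A$-cycles, of which the first $\delta$ are the vanishing cycles. The Jacobian of a smooth fibre is then $(\CC^*)^p/\langle\Pi_1,\dots,\Pi_p\rangle$. All entries of the $\Pi_l$ are units on $B$, except that for $l\leqslant\delta$ the $l$-th entry of $\Pi_l$ is $\varepsilon_l$ times a unit \cite[Chapter III]{Fay}. On the nodal curve, the first $\delta$ coordinates are the gluing parameters of line bundles. The last $h$ entries of $\Pi_l$, for $l\leqslant\delta$, represent $\pm(q'_l-q''_l)$ in $\Pic^0(\tC)$.

Let $\ell\in(\CC^*)^p$ be a holomorphic lift of $\L^r(\sum a_jx_j)$. For nearby points $y,z$, let $e(y,z)$ be the lift of $\O(y-z)$ obtained by integrating along a short path. It tends to $1$ as $y$ and $z$ approach the same point, with one exception. If that point is the $l$-th node, the $l$-th coordinate has an additional factor $u_l(y)/u_l(z)$. The equation of $Z$ on smooth curves is
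\begin{equation}\label{eq:periods}
\ell\cdot\prod_je(y_j,z_j)^{b_j}=\prod_{l=1}^p\Pi_l^{w_l}\quad\text{for some }w\in\ZZ^p.
\end{equation}
When $y$ and $z$ tend to the $l$-th node, we have $|\varepsilon_l|\ll|u_l(y)/u_l(z)|\ll|\varepsilon_l|^{-1}$. Taking logarithms of absolute values in \eqref{eq:periods} shows that $w$ is bounded along any sequence converging to the diagonals. We may assume it constant.

Suppose that no pair $(y_j,z_j)$ tends to the $l$-th node. Then $w_l=0$, and in the limit \eqref{eq:periods} confines the $l$-th coordinate of $\ell$ to a countable set. This coordinate varies freely along $W$, so this does not happen at a very general point. We have proved (1).

If $\delta=s$, it follows that each node receives exactly one pair, say the $l$-th one. The $l$-th coordinate of \eqref{eq:periods} gives $|w_l|<b_l$. In the limit, the last $h$ coordinates give \eqref{eq:relation}, up to the signs of the $w_l$.

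Conversely, suppose that such a $\bfw$ exists. Take $\varepsilon_l=t^{2b_l}$, $u_l(y_l)=c_lt^{b_l+w_l}$ and $u_l(z_l)=t^{b_l-w_l}$, and let $t\to0$. For suitable constants $c_l$, this solves \eqref{eq:periods} in the limit. By versality we can adjust $\L$ to solve it exactly. So $Z$ meets the diagonals over $W$, in finitely many points of each very general fibre. Near these points the intersection is finite over its image in $\Sigma$, so it is proper. Its multiplicities are therefore positive, which proves (2).
\end{proof}

\section{The sheaf formula}\label{sec:formula}

We can now compare stable maps and sheaves on K3 surfaces.

\begin{theo}\label{theo:formula}
Let $\beta\in\Lambda$ have divisibility $m$, with $H\cdot\beta>0$, and let $2g-2+n>0$. There are rational numbers $c(k,\bfa',\bfb)$, almost all zero and depending only on $(g,\bfa,\beta^2,m)$, such that
\[\ev_*\big(\st^*\DR_g(\bfa)\cap[\Mb_{g,n}(\pi,\beta)]^\red\big)=\sum_{k|m}\ \sum_{\bfa',\bfb}c(k,\bfa',\bfb)\,\sF_{\beta/k}(\bfa';\bfb)\quad\text{in }\CH^n(\X^n).\]
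\end{theo}

\begin{proof}
\textbf{Step 1: A local identity.} Consider the types with $k|m$ and $k^2(2h+2\delta-2)=\beta^2$. Only finitely many triples $(k,h,\delta)$ occur. By Proposition~\ref{prop:universal}, each of our cycles defines a finitely supported function on this set of types.

To $\omega=(k,h,\delta,r,\bfa',\bfw)$ we attach the cycle $Z_\omega=\sK^{k,r}_{\bfa',\bfb}$, where $b_l=|w_l|+1$ for $1\leqslant l\leqslant\delta$. By Proposition~\ref{prop:triangular}, its coefficient at $\omega$ is nonzero. Any other type at which it is nonzero has
\begin{itemize}
\item a larger $k$, or
\item the same $k$ and a smaller $\delta$, or
\item the same $k$ and $\delta$, and a smaller value of $r+\sum|w_l|$.
\end{itemize}
This order is well founded. Hence the $Z_\omega$ span all finitely supported functions, and there are constants $c_\omega$, almost all zero, such that
\begin{equation}\label{eq:local}
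\sG_{g,\bfa}=\sum_\omega c_\omega Z_\omega .
\end{equation}

By Proposition~\ref{prop:structure}, this is an equality of cycles in every versal unobstructed family at a divisor $D$ such that $D^2=\beta^2$ and the greatest common divisor of the $m_i$ divides $m$. Indeed, if a nearby divisor has the form $kC$, then $k$ divides the class of $D$ in $H_2(\U,\ZZ)=H_2(D,\ZZ)$, so only the above types occur. By Lemmas~\ref{lem:enlarge} and \ref{lem:restriction}, the identity holds in every regular family at such a divisor.

\medskip
\textbf{Step 2: Algebraic cycles.} Let $B_\beta\to Y$ be the Hilbert scheme of divisors of class $\beta$. Embed $\X$ in a projective bundle $\PP$ over $Y$ by $jH$, with $j\gg0$. Let $Q\to B_\beta$ parametrize the morphisms $\phi\colon D\to\PP$ over $Y$ such that $H^1(\phi^*\O(1))=0$ and $\L=\phi^*\O(1)(-jH)$ has degree zero on every component. The scheme $Q$ is smooth over the relative Picard stack, hence over $B_\beta$. The given embedding defines a section $e\colon B_\beta\to Q$, along which $\L$ is trivial.

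We repeat the constructions of Section~\ref{sec:local} on $Q\times_Y\X^n$. We use the flat pull-backs to $Q$ of the reduced class of stable maps and of the spaces $M_{\beta/k}$. The bundle $\L$ is only defined on the curves, but this is enough. Over the reduced substack of the space of stable maps, which has the same Chow groups, the universal map factors through the image curve.

\medskip
\textbf{Step 3: Comparison.} Fix a point $(S,D,\L)$ of $Q$. Take $T=Y\times\mathbb D\times\mathbb B$ near this point, with $\mathbb D$ as in Section~\ref{sec:reduced}. Here the ball $\mathbb B$ parametrizes line bundles on a neighbourhood of $D$, is centred at an extension of $\L$, and is submersive onto $\Pic(D)$. For this local family, $B=B_\beta\times\mathbb B$, the virtual class is the reduced class, and $M=M_\beta\times\mathbb B$ is smooth of the expected dimension. The same holds for $D/k$.

On a K3 surface, integral curves of geometric genus $h$ move in dimension at most $h$, because the normal sheaf of the normalization has degree at most $2h-2$ modulo torsion. Condition \eqref{eq:torsion} has codimension $\sum h_i$ in $\mathbb B$. Hence $\dim\Sigma\leqslant\dim Y+\dim\mathbb B+n=N$. The family is regular and \eqref{eq:local} holds on it.

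Both $Q$ and $B_\beta\times\mathbb B$ are smooth over the relative Picard stack, and our constructions commute with smooth base change. So on $Q\times_Y\X^n$ they also give cycles, and \eqref{eq:local} holds there as an equality of algebraic cycles.

\medskip
\textbf{Step 4: Restriction to the trivial bundle.} The section $e$ is a regular embedding. We apply $e^!$ to \eqref{eq:local} and push forward to $\X^n$. By Section~\ref{sec:DR}, the left side becomes the left side of the theorem.

Along $e$ the bundle $\P$ is trivial. The cycle $\sK_{\bfa'}$ is the leading term of the Riemann--Roch class of $\K_{\bfa'}$, and leading terms are compatible with Gysin maps and proper push-forward \cite[Chapter 18]{Ful}. So $\sK_{\bfa'}$ becomes $\sF_\beta(\bfa')$. Taking traces and multiples, $\sK^{k,r}_{\bfa',\bfb}$ becomes $\sF_{\beta/k}(\bfa';\bfb)$, for every $r$.
\end{proof}

\section{Gromov--Witten cycles are tautological}\label{sec:tautological}

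We now deduce the main result. When $2g-2+n\leqslant0$, we take $\alpha=1$.

\begin{theo}\label{theo:tautological}
Let $\beta\in\Lambda$ with $H\cdot\beta>0$. For all $k_i\geqslant0$ and every tautological class $\alpha$ on $\Mb_{g,n}$,
\[\ev_*\Big(\psi_1^{k_1}\cdots\psi_n^{k_n}\cdot\st^*\alpha\cap[\Mb_{g,n}(\pi,\beta)]^\red\Big)\in\sR^*(\X^n).\]
For any projective K3 surface $S$ and any nonzero effective class $\beta$, the corresponding cycle on $S^n$ lies in the Beauville--Voisin ring.
\end{theo}

\subsection{Integrals over moduli of sheaves}

\begin{prop}\label{prop:sheaves}
The classes $\sF_\beta(\bfa;\bfb)$ belong to $\sR^*(\X^n)$.
\end{prop}

The proof involves some auxiliary moduli spaces. A \emph{pair} is a pure one-dimensional sheaf $F$ with a nonzero section $s$. Write $d(F)=H\cdot c_1(F)$. For $\tau>0$, a pair is $\tau$-semistable if every nonzero subsheaf $F'$ satisfies
\[\frac{\chi(F')+\epsilon\tau}{d(F')}\leqslant\frac{\chi(F)+\tau}{d(F)},\]
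where $\epsilon=1$ if $s$ is a section of $F'$ and $\epsilon=0$ otherwise. For fixed $(\beta,\chi)$ there are finitely many walls in $\tau$, and the semistable pairs have projective GIT moduli spaces \cite{He}. We write $P^\tau$ for the moduli space when $\tau$ is not a wall.

Let $\mathfrak X$ be either the stack of $\tau$-semistable pairs, or the stack of semistable sheaves rigidified by scalars, of class $(\beta,\chi)$ over $Y$. Fixing the determinant gives it a reduced quasi-smooth derived structure, as in \cite{STV}. For pairs, the tangent complex is built from $R\mathrm{Hom}([\O\to F],F)$, which has no cohomology in degrees $\geqslant2$.

Choose $j$ such that all the sheaves $F(jH)$ are globally generated and have no $H^1$. Let $\V$ be the bundle of their sections and $\Fl\to\mathfrak X$ its bundle of complete flags $\V_\bullet$. We consider relatively ample rational linearizations
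\[\eta=\sum\eta_i\,\V_i/\V_{i-1}+t\,\vartheta,\qquad\vartheta=\det R\Gamma(\FF(H))\otimes\det R\Gamma(\FF)^{-1},\]
of total weight zero in the case of sheaves. We take GIT quotients relative to the good moduli space of $\mathfrak X$. If there are no strictly semistable points, the semistable locus $\Fl^\eta$ is a proper Deligne--Mumford stack over $Y$. We call it a \emph{flag space}.

A \emph{descendent} on such a space is a class built from $\ch(\FF)$, the Chern roots of the flag and tautological classes, by products and by push-forward along factors $\X$. For sheaves, we normalize $\FF$ by the condition $c_1(\V)=0$. We call a space \emph{tautological} if every descendent, capped with the reduced class, pushes forward into $\sR^*(\X^n)$. A bundle of flags in $\V$ is tautological if and only if its base is. One direction uses the Euler class of the relative tangent bundle, and the other the push-forward formula for flag bundles.

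\begin{proof}[Proof of Proposition~\ref{prop:sheaves}]
We prove that all flag spaces are tautological, by induction on $H\cdot\beta$, for all $\Lambda$ and $\chi$ at once.

\medskip
\textbf{Step 1: Changing the linearization.} We claim that the push-forwards of a descendent from two flag spaces over the same $\mathfrak X$ agree modulo $\sR^*(\X^n)$.

The stabilizer of a polystable point of $\Fl$ is reductive and preserves a complete flag. So its identity component is a torus. If this torus is nontrivial, it decomposes $F$ and the flag, and $\eta$ has weight zero on the scalars of each summand that does not carry $s$. A decomposition into three summands thus imposes two independent linear conditions on $\eta$. Along a general segment $[\eta_-,\eta_+]$, only decompositions $F=F_1\oplus F_2$ occur, and the corresponding walls are crossed transversally.

The master space of the segment is the GIT quotient of $\PP(\eta_-\oplus\eta_+)\to\Fl$; see \cite{Tha,Moc}. By the above, it is a Deligne--Mumford stack, proper over $Y$. It carries a reduced class and a $\CC^*$-action. Its fixed loci are $\Fl^{\eta_-}$, $\Fl^{\eta_+}$ and the loci of split objects on the walls. By virtual localization \cite{GP}, the difference of the two push-forwards is a sum of residues of integrals over the split loci.

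Semistability of a split object can be tested with the centralizer of the splitting. Hence, up to a finite gerbe, each split locus is a product $Z_1\times_{Y'}Z_2$ of flag spaces for classes $\beta_1,\beta_2$ of smaller degree. Its virtual class is given by the splitting rule of Section~\ref{sec:reduced}. Its virtual normal bundle is made of $R\mathrm{Hom}(\FF_1,\FF_2)$, $R\mathrm{Hom}(\FF_2,\FF_1)$, $R\Gamma(\FF_2)$ and homomorphisms between graded pieces of the flags.

The relative twist of $\FF_1$ and $\FF_2$ is determined by the trivialization of $\eta_+-\eta_-$, so it is a descendent. By Grothendieck--Riemann--Roch, the integrand is a sum of products of descendents on $Z_1$ and $Z_2$. The claim follows by induction.

\medskip
\textbf{Step 2: Pairs.} Let $\tau$ be a wall. The weight of $\vartheta$ on a summand $F_2$ is $d(F_2)>0$. By the Hilbert--Mumford criterion, the flag spaces for $t\gg0$ and $t\ll0$ are the flag bundles over $P^{\tau'}$ for $\tau'$ on the two sides of the wall. By Step 1, it is enough to treat $P^\tau$ for $\tau\gg0$, where the section has finite cokernel.

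This space is the relative Hilbert scheme of points on the curves of $B_\beta$. It is the zero locus of the tautological section of $\O(\D)^{[l]}$ on $B_\beta\times_Y\X^{[l]}$, where $l=\chi+\beta^2/2$. Its reduced class is the corresponding Euler class, and $B_\beta$ is the virtual projective bundle of $R\pi_*\O(\beta)$ \cite[Appendix A]{KT}. The sheaf $\FF$ is the dual of the ideal of the points in the curve.

Push-forward along $B_\beta\to Y$ produces Segre classes of $R\pi_*\O(\beta)$, which are tautological. We are left with the push-forward from $\X^{[l]}\times_Y\X^n$ of a polynomial in tautological classes and Chern classes of the universal ideal. This lies in $\sR^*(\X^n)$ by the recursion of \cite{EGL}. That recursion uses only nested Hilbert schemes and identities in K-theory, so it holds in Chow groups \cite[Proposition 2.6]{Voi} and over a base.

\medskip
\textbf{Step 3: Sheaves.} Choose $\eta$ so that the line $\V_1$ has much larger weight than the rest of the flag. Semistability then means that $\V_1$ lies in no proper subsheaf of the same slope. So $\Fl^\eta$ is a flag bundle over the space $P^\tau$, with $\tau$ small, for the sheaves $F(jH)$. It is tautological by Step 2. By Step 1, so are the other flag spaces. This completes the induction.

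\medskip
For $\chi=1$ every semistable sheaf is stable, and $\Fl^\eta$ is the flag bundle over $M_\beta$. So $M_\beta$ is tautological. The Chern characters of the $\FF^{(a)}$ and of the relative tangent bundle of $M_\beta$ are descendents. Grothendieck--Riemann--Roch gives $\sF_\beta(\bfa)\in\sR^*(\X^n)$, and traces preserve the tautological rings.
\end{proof}

\subsection{From double ramification cycles to descendents}

\begin{proof}[Proof of Theorem~\ref{theo:tautological}]
We argue by induction on $H\cdot\beta$, for all $\Lambda$ at once. Call a class $\alpha$ on $\Mb_{g,n}$ \emph{good} if $\ev_*(\st^*\alpha\cap[\Mb_{g,n}(\pi,\beta)]^\red)$ is tautological. We use three facts.
\begin{enumerate}
\item[(a)] $\DR_g(\bfa)$ is good, by Theorem~\ref{theo:formula} and Proposition~\ref{prop:sheaves}.
\item[(b)] Let $p$ forget a marking. If $\alpha$ is good, so is $p_*\alpha$. If $p^*\alpha$ is good, so is $\alpha$, by the divisor equation for $\bar H$.
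\item[(c)] A decorated boundary stratum is good if the decoration of each vertex is good.
\end{enumerate}
For (c), distribute $\beta$ among the vertices. Vertices of degree zero contribute Hodge integrals times Chern classes on a small diagonal. Terms with at least two vertices of nonzero degree are tautological by the splitting rule and the induction.

We show that all tautological classes are good by induction on $g$. For $g=0$ the fundamental class is a double ramification cycle and the tautological ring is spanned by strata, so (a) and (c) suffice.

Let $g\geqslant1$, and let $\I$ be the span of the decorated strata with no vertex of genus $g$. This is an ideal, stable under pull-back and push-forward by $p$. Its elements are good by (c).

\medskip
\textbf{Step 1: Powers of the theta class.} Put
\[\Theta(\bfa)=\frac12\sum a_i^2\psi_i-\frac12\sum_{|I|\geqslant2}\Big(\sum_{i\in I}a_i\Big)^2\delta_{0,I},\]
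where $\delta_{0,I}$ is the divisor with a rational tail carrying the markings in $I$. Modulo $\I$, Pixton's class in degree $d$ is $\Theta(\bfa)^d/d!$. It equals $\DR_g(\bfa)$ for $d=g$ \cite{JPPZ} and vanishes for $d>g$ \cite{CJ}. So $\Theta(\bfa)^d$ is good for $d\geqslant g$.

To treat smaller $d$, write
\[\Theta(a_1-t,a_2,\dots,a_n,t)=p^*\Theta(\bfa)+tX_1+t^2X_2 .\]
The class $X_2$ has degree $g$ on the fibres of $p$. Over curves with rational tails, let $Z$ be the twist of $\sum a_ip_i$ of multidegree zero. Then $\Theta(\bfa)=-\frac12p_*(Z^2)$, and $X_1$ equals $-Z$ up to a class pulled back from the base. Hence $p_*X_1^2\equiv-2\Theta(\bfa)$ modulo $\I$. Taking the coefficient of $t^2$, we obtain
\[[t^2]\ p_*\Theta(a_1-t,a_2,\dots,a_n,t)^d\equiv d(g-d+1)\,\Theta(\bfa)^{d-1}\pmod\I .\]
The factor is nonzero for $1\leqslant d\leqslant g$. By (b) and descending induction, $\Theta(\bfa)^d$ is good for all $d\geqslant0$.

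\medskip
\textbf{Step 2: Monomials in $\psi$ classes.} We show by induction on $d$ that monomials of degree $d$ are good, for all $n$. By (c), strata decorated by $\psi$ classes of total degree less than $d$ are good. Step 1 then shows that $(\sum a_i^2\psi_i)^d$ is good whenever $\sum a_i=0$.

A polynomial in the $a_i^2$ that vanishes on this hyperplane also vanishes on all the $2^{n-1}$ hyperplanes $\sum\pm a_i=0$. So if $2^{n-1}>2d$, the monomials of degree $d$ in the $a_i^2$ are linearly independent on the hyperplane. In that range every $\psi$-monomial of degree $d$ is good.

The pull-back of a $\psi$-monomial under $p$ differs from the same monomial by strata with decorations of smaller degree. By (b), the result descends to all $n$. Push-forwards of $\psi$-monomials give all monomials in $\psi$ and $\kappa$ classes. By (b) and (c), every tautological class in genus $g$ is good.

\medskip
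\textbf{Step 3: Descendents.} We argue by induction on $\sum k_i$. The divisor equation reduces us to $2g-2+n>0$, up to terms with smaller $\sum k_i$. The difference $\psi_i-\st^*\psi_i$ is the boundary divisor where the $i$-th marking lies on a two-pointed genus zero piece of nonzero degree. Splitting along it gives terms with smaller $\sum k_i$, or with classes of smaller degree. This proves the first statement.

For the second, take $\Lambda=\Pic(S)$ and any ample $H$, and restrict to the fibre $S^n$. Classes of positive codimension on $Y$ and classes pushed forward from proper Noether--Lefschetz loci restrict to zero. The class $c_2(T_S)=24\,o$ is a multiple of $H^2$ \cite{BV}.
\end{proof}

\subsection{The multiple cover formula}

\begin{coro}\label{coro:MCF}
Let $\beta$ be an ample class of divisibility $m$ on a K3 surface $S$, and let $\alpha$ be a homogeneous tautological class on $\Mb_{g,n}$. There is a polynomial, depending only on $(\alpha,\beta^2,m)$, such that
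\[\ev_*\big(\st^*\alpha\cap[\Mb_{g,n}(S,\beta)]^\red\big)=P_{\alpha,\beta^2,m}(\Delta,\beta,o)\quad\text{in }\CH^*(S^n).\]
If $n\leqslant43$, or if $S$ has finite-dimensional motive, then \eqref{eq:MCF} holds in $\CH^*(S^n)$ if and only if it holds in cohomology.
\end{coro}

\begin{proof}
Apply Theorem~\ref{theo:tautological} with $H=\beta/m$ and $\Lambda=\ZZ H$. The stack $Y$ is connected, and a tautological class restricts to the same polynomial on every fibre.

Both sides of \eqref{eq:MCF} lie in the Beauville--Voisin ring. If the motive of $S$ is finite-dimensional, this ring injects into cohomology \cite{Yin}. For a very general fibre the transcendental lattice has rank $21$, and the ring injects for $n\leqslant2\cdot21+1$ \cite[Proposition 2.2]{Voi}. The cohomological identity is invariant under deformation, and the identity in the Chow ring specializes from a very general fibre to every fibre.
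\end{proof}

\end{document}
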